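\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{con}{Conventions}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\av}{av}
\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\TT{\mathbb{T}}
\newcommand\PP{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cT{\mathcal{T}}
\newcommand\ba{\mathbf{a}}
\newcommand\bb{\mathbf{b}}

\title{Canonical ampleness for intermediate hyperbolicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kobayashi's canonical ampleness conjecture from hyperbolic manifolds to manifolds which are only $p$-measure hyperbolic in Eisenman's sense. Let $X$ be a $p$-analytically hyperbolic projective manifold of dimension $n$, with $n\geq 2p$ and $4n>(p+1)^2$. We prove that $K_X$ is nef, and that it is ample as soon as it is semiample. In particular, no Calabi--Yau manifold is $p$-analytically hyperbolic in this range. Granting the recently announced abundance theorem, every $2$-analytically hyperbolic projective manifold of dimension at least four has ample canonical bundle.
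\end{abstract}

\maketitle

\section*{Introduction}

The conjectures of Kobayashi and Lang \cite{Kob,Lang} predict that hyperbolicity forces positivity of the canonical bundle. Etesse, Javanpeykar and Rousseau \cite{EJR,Ete} proposed to study these conjectures along the scale of \emph{intermediate} hyperbolicities, which goes back to Eisenman \cite{Eis}. In this paper we deduce positivity of the canonical bundle from an intermediate analytic hyperbolicity.

\begin{definition}[$p$-analytic hyperbolicity]
A compact Hermitian manifold $X$ is \emph{$p$-analytically hyperbolic} if there is a constant $C$ such that every holomorphic map $H\colon\DD^p\to X$ from the unit polydisc satisfies
\[
|\partial_1H\wedge\dots\wedge\partial_pH|(0)\leq C.
\]
\end{definition}

Equivalently, the $p$-th Kobayashi--Eisenman pseudometric is bounded below by a metric. This is also called strong $p$-measure hyperbolicity; see \cite{Dem,Ete}. For $p=1$ it is Kobayashi hyperbolicity, and the condition weakens as $p$ grows. It holds when $\bigwedge^p\Omega^1_X$ is ample \cite{Dem}. In the converse direction, the case $p=1$ was settled recently.

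\begin{theorem}[OpenAI \cite{OAIa}]
A compact Kobayashi hyperbolic K\"ahler manifold has ample canonical bundle.
\end{theorem}

See \cite{Iwai} for an exposition, \cite{LSWZ} for another proof, and \cite{QT} for the removal of the K\"ahler assumption. For $p\geq2$ much less is known. Measure hyperbolic projective surfaces are of general type, by the classification of surfaces and the existence of elliptic curves on K3 surfaces \cite{GG,MM}. Etesse \cite{Ete} proved that an $(n-1)$-analytically hyperbolic $n$-fold has finitely many automorphisms, and \cite{EJR} contains algebraic counterparts of this finiteness. To our knowledge, it was not known whether a Calabi--Yau manifold of higher dimension can be $2$-analytically hyperbolic. Two features of the case $p=1$ are missing: a bound on Jacobians does not make the maps $\DD^p\to X$ a normal family, and the boundary-unitary holomorphic frames used in \cite{OAIa} need not exist over a polydisc.

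\subsection{From intermediate hyperbolicity to canonical ampleness}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a complex projective manifold of dimension $n$, and let $p\geq1$ satisfy
\begin{equation}\label{eq:range}
n\geq2p\qquad\text{and}\qquad 4n>(p+1)^2.
\end{equation}
If $X$ is $p$-analytically hyperbolic, then $K_X$ is nef. If moreover $K_X$ is semiample, then it is ample.
\end{theorem}

For $p\leq5$, condition \eqref{eq:range} is just $n\geq 2p$. In large dimension it allows every $p<2\sqrt n-1$. A numerically trivial canonical bundle is torsion, so we obtain the following.

\begin{corollary}\label{cor:CY}
A projective manifold of dimension $n$ with numerically trivial canonical bundle is not $p$-analytically hyperbolic for any $p$ satisfying \eqref{eq:range}.
\end{corollary}

The abundance conjecture says that a nef canonical bundle is semiample, and a proof has been announced in \cite{OAIb}. It is used only in the next statement.

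\begin{corollary}\label{cor:ab}
Assume abundance in dimension $n$. Under \eqref{eq:range}, every $p$-analytically hyperbolic projective manifold of dimension $n$ has ample canonical bundle. This applies to $p=2$ for all $n\geq4$.
\end{corollary}

Such a manifold is then of general type, and it is $n$-algebraically hyperbolic by \cite{EJR}. Our method does not reach $p=n$, so it leaves open Kobayashi's question on the automorphisms of measure hyperbolic manifolds, which motivated \cite{EJR}. It also does not allow an exceptional set. Some restriction of this kind is necessary: by \cite{Oka}, for large $p$ there are projective manifolds, not of general type, which are $p$-analytically hyperbolic modulo a proper closed subset.

\subsection{Large discs as substitutes for rational curves}
On a Calabi--Yau $n$-fold a rational curve moves in a family of dimension at least $n-3$. Corollary \ref{cor:CY} would therefore be easy if one knew that simply connected Calabi--Yau manifolds contain rational curves, but this is a well-known open problem. We work with the following weaker objects.

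\begin{definition}[Fast discs]
A sequence of holomorphic maps $f_j\colon\DD\to X$ is \emph{fast} if
\[
|f_j'(0)|\to\infty\qquad\text{and}\qquad \area(f_j)\leq|f_j'(0)|^{o(1)}.
\]
\end{definition}

A rational curve carries a fast sequence, and a complex torus carries none. The proof of Theorem \ref{thm:main} has two parts.

\begin{theorem}\label{thm:discs}
Let $Y$ be a projective manifold of dimension $n\geq2$ whose Ricci-flat K\"ahler metrics have holonomy $\mathrm{SU}(n)$ or $\mathrm{Sp}(n/2)$. Then $Y$ carries a fast sequence of discs.
\end{theorem}

\begin{theorem}\label{thm:poly}
Let $X$ be a projective manifold of dimension $n$, let $\sigma$ be a pluricanonical form on $X$, and set $U=\{\sigma\neq0\}$. Let $\pi\colon U\to\CC^q$ be a proper holomorphic map, with $q\geq0$. Assume that $U$ contains no complete rational curve, and that $\pi^{-1}(0)$ carries a fast sequence of discs. If $4n>(p+1)^2$, then $X$ is not $p$-analytically hyperbolic.
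\end{theorem}

The proof of Theorem \ref{thm:discs} uses the second variation of an extremal disc along a boundary-unitary frame. This technique is due to Du--Guo--Xie \cite{DGX} and OpenAI \cite{OAIa}. We apply it to a functional whose second variation only sees a thin collar of the boundary.

Theorem \ref{thm:poly} is the heart of the paper. The implicit function theorem deforms a disc $f$ only by an amount which is exponentially small in $\area(f)+\log|f'(0)|$. We show that some \emph{nearby} disc can be deformed, in all directions at once, by an amount which is only polynomially small. For fast discs this loss is negligible, and a determinant computation takes the place of the dimension count for rational curves.

\subsection{Outline of paper}
Section \ref{sec:rat} deals with rational curves, and Section \ref{sec:cone} contains a deformation lemma which is used twice. Theorems \ref{thm:discs} and \ref{thm:poly} are proved in Sections \ref{sec:discs} and \ref{sec:poly}. In Section \ref{sec:end} we deduce Theorem \ref{thm:main}.

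\begin{con}
We work over $\CC$, and manifolds are connected. We write $\DD_r=\{|z|<r\}$, $\DD=\DD_1$ and $\TT=\partial\DD$. A \emph{disc} is a holomorphic map defined on $\DD$. The symbol $\av$ denotes a mean value, and $d\lambda$ is Lebesgue measure. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. If $\omega=dd^c\varphi$ is a K\"ahler form, then $|v|^2$ is the Levi form of $\varphi$ at $v$. Thus $f^*\omega=\frac1\pi|f'|^2d\lambda$, and $\area(f)=\int_\DD f^*\omega$. We let $H^\infty$ be the algebra of bounded holomorphic functions on $\DD$, and $\cA=H^\infty\cap C^0(\overline\DD)$. Both carry the supremum norm.
\end{con}

\section{Intermediate hyperbolicity and rational curves}\label{sec:rat}

Suppose that a holomorphic map $\CC\times\DD^{p-1}\to X$ has rank $p$ somewhere. Rescaling the first variable shows that $X$ is not $p$-analytically hyperbolic. Mori's theory turns this remark into the following lemma.

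\begin{lemma}\label{lem:rat}
Let $X$ be a $p$-analytically hyperbolic projective manifold of dimension $n\geq2p$. Then $K_X\cdot C>0$ for every rational curve $C\subset X$. In particular, $K_X$ is nef.
\end{lemma}

\begin{proof}
Otherwise, choose $C$ of minimal degree for a fixed polarization among the rational curves with $K_X\cdot C\leq0$. A reducible or non-reduced degeneration of $C$ would have a component of the same kind and of smaller degree. So an irreducible component $\mathcal V$ of the space of rational curves containing $C$ is unsplit. If $l$ is the dimension of its locus, deformation theory and bend-and-break \cite[II.1.14, IV.2]{Kol} give
\[
n-3\leq\dim\mathcal V\leq2l-2.
\]
Hence $l\geq p$, and the evaluation map yields a holomorphic map $\PP^1\times\DD^{p-1}\to X$ of generic rank $p$. This is a contradiction. Nefness follows from the cone theorem.
\end{proof}

We will also use a standard consequence of Brody's lemma \cite{Bro}. Consider discs of area at most $A$ in a compact set $V\subset\PP^N$, with derivatives that are not locally bounded. They give a non-constant entire curve in $V$ of area at most $A$, which extends to a rational curve. Therefore \emph{discs of bounded area in $V$ have locally bounded derivatives if $V$ contains no rational curve}. The same holds for any $V$ if the Fubini--Study area is at most $1/2$.

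\section{Deforming discs in the affine cone}\label{sec:cone}

Let $X\subset\PP^N$ be a projective manifold. Let $\widehat X\subset\CC^{N+1}$ be its affine cone, with coordinates $y_0,\dots,y_N$, and let $\varpi\colon\widehat X\setminus\{0\}\to X$ be the projection. Let $P$ be a column of generators of the ideal of $\widehat X$.

On the affine variety $\widehat X\cap\{y_i\neq0\}$, the Jacobian matrix $dP$ has constant rank, and its kernel is the tangent bundle. Its kernel and image are therefore direct summands. After clearing denominators we get, for every large $k$, polynomial matrices $S_i$ with
\[
dP\cdot S_i\cdot dP=y_i^k\,dP\qquad\text{on }\widehat X.
\]
The next lemma is a form of Tougeron's implicit function theorem \cite{Tou}.

\begin{lemma}\label{lem:deform}
Let $\mathcal R$ be $H^\infty$ or $\cA$. Let $F\in\mathcal R^{N+1}$ map $\DD$ to $\widehat X\setminus\{0\}$, and set
\[
\cT_F=\{\eta\in\mathcal R^{N+1}: dP(F)\eta=0\}.
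\]
Let $b=\sum b_iF_i^k$ be non-zero, where $b_i\in\mathcal R$. Then there is a holomorphic map $\eta\mapsto F_\eta\in\mathcal R^{N+1}$, defined near $0\in\cT_F$, such that $P(F_\eta)=0$ and $F_\eta=F+b^2\eta+O(\|\eta\|^2)$.
\end{lemma}

\begin{proof}
Put $J=dP(F)$ and $S=\sum b_iS_i(F)$, so that
\begin{equation}\label{eq:JSJ}
JSJ=bJ.
\end{equation}
Write $P(F+by)=bJy+b^2R(y)$, where $R$ is a polynomial map with coefficients in $\mathcal R$ vanishing to order two at $0$. By the implicit function theorem, the equation $v=-R(b\eta+Sv)$ has a solution $v=O(\|\eta\|^2)$ which is holomorphic in $\eta$. Set $F_\eta=F+b(b\eta+Sv)$. Then $P(F_\eta)=bJSv-b^2v$, and so $JS\cdot P(F_\eta)=0$ by \eqref{eq:JSJ}.

Let $r$ be the codimension of $\widehat X$, and let $z$ vary near a point where $b\neq0$. The system $J(z)S(z)P(y)=0$ amounts to $r$ equations vanishing on $\widehat X$, and its differential $b(z)J(z)$ at $F(z)$ has rank $r$. It therefore defines $\widehat X$ near $F(z)$. So for small $\eta$ the function $P(F_\eta)$ vanishes on an open subset of $\DD$, hence everywhere.
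\end{proof}

\section{Fast discs on Calabi--Yau manifolds}\label{sec:discs}

In this section we prove Theorem \ref{thm:discs}. Embed $Y\subset\PP^N$, and let $\omega\in c_1(\mathcal O(1))$ be the Ricci-flat metric \cite{Yau}. Let $\|\cdot\|$ be a Hermitian norm on $\mathcal O(-1)$ with $dd^c\log\|\cdot\|^2=\varpi^*\omega$ on $\widehat Y\setminus\{0\}$.

Suppose that $Y$ carries no fast sequence. Then there are constants $C$ and $e\geq1$ such that
\begin{equation}\label{eq:poly}
|f'(0)|\leq C(1+\area f)^e\qquad\text{for every disc }f\text{ in }Y.
\end{equation}
In particular, a family of discs with locally bounded area is normal.

\subsection{Varying the Green potential}
A \emph{variation} of a disc $f$ is a family of discs $f_t$ with $f_0=f$, such that $f_t(z)$ is holomorphic in $(t,z)$ near $\{0\}\times\DD$. Its \emph{field} is $\xi=\partial_tf_t|_{t=0}$.

For a small number $w>0$, let $\nu$ be normalized Lebesgue measure on $\{1-5w\leq|z|\leq1-w\}$. Define
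\[
u_f(z)=\int_\DD\log\Big|\frac{1-\bar\zeta z}{z-\zeta}\Big|^2f^*\omega(\zeta),\qquad E(f)=\int u_f\,d\nu.
\]
By Fubini's theorem, $E(f)$ is the integral against $f^*\omega$ of a positive continuous function, which is at least $2w$ on $\DD_{1-w}$. So $E$ is lower semicontinuous, and
\begin{equation}\label{eq:coercive}
E(f)\geq2w\int_{\DD_{1-w}}f^*\omega.
\end{equation}
The following lemma requires no boundary regularity of $f$.

\begin{lemma}\label{lem:frame}
Let $E(f)<\infty$. There are a holomorphic frame $\Phi_1,\dots,\Phi_n$ of $f^*T_Y$ whose Gram matrix has determinant $1$, and holomorphic functions $\theta_j\to1$ locally uniformly on $\DD$, with the following property. Each $\xi=\theta_jz\Phi_i$ is the field of a variation $f_t$ such that $E(f_t)\leq\widetilde E(t)$, where $\widetilde E$ is smooth and
\[
\widetilde E(0)=E(f),\qquad \partial_t\partial_{\bar t}\widetilde E(0)\leq1-\int|\xi|^2d\nu.
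\]
\end{lemma}

\begin{proof}
Put $u=u_f$. Since $dd^cu=-f^*\omega$, there is a holomorphic lift $F$ of $f$ with $\|F\|^2=e^{-u}$. It is bounded. The circular means of the Green potential $u$ tend to $0$, so $\|F\|=1$ almost everywhere on $\TT$.

\emph{The frame.} For $r<1$, the Wiener--Masani factorization (\cite{WM}; see \cite{Lem} for the smooth version) gives a holomorphic frame of $f^*T_Y$ on $\DD_r$ which is continuous up to the boundary and unitary there. As $\omega$ is Ricci-flat, the logarithm of its Gram determinant is harmonic, hence zero. Let $a$ be an integer bounding the curvature of $\omega$. For each member $\Phi$ of the frame, $\log|\Phi|^2-au$ is subharmonic, hence non-positive. Letting $r\to1$ along a subsequence, we get a frame on $\DD$ with Gram determinant $1$ and $|\Phi_i|\leq\|F\|^{-a}$.

\emph{The multipliers.} Fix $k>a$ as in Section \ref{sec:cone}, and let $\mathfrak a=(F_0^k,\dots,F_N^k)\subset H^\infty$. The vector with components $F_l^{a+2}\,d(y_j/y_l)(\Phi_i)$, $0\leq j\leq N$, is holomorphic and bounded. It lies in $\cT_F$ and projects to $F_l^{a+1}\Phi_i$. Hence $bz\Phi_i$ has a lift $\eta\in\cT_F$ for every $b\in\mathfrak a$.

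Suppose that an inner function $\iota$ divides all the $F_l$. Then $\iota$ has no zeros and $-\log|\iota|^2\leq u+C$. A harmonic minorant of a Green potential is non-positive. So $1/\iota$ is bounded, and $\iota$ is constant. By Beurling's theorem \cite[II.7]{Gar}, there are thus $c_j\in\mathfrak a$ tending to $1$ in $H^2$. Multiply $c_j$ by the outer function which has boundary modulus $\min(1,1/|c_j|)$ and is positive at $0$. This gives $b_j\in\mathfrak a$ with $|b_j|\leq1$ and $b_j(0)\to1$. We take $\theta_j=b_j^3$.

\emph{The variation.} Apply Lemma \ref{lem:deform} with $b=b_j$ to a lift $\eta$ of $b_jz\Phi_i$, and let $f_t$ be the disc defined by $F_{t\eta}$. Its field is $\xi=\theta_jz\Phi_i$. By the Riesz decomposition, $u_{f_t}+\log\|F_{t\eta}\|^2$ is at most the Poisson integral of $\log\|F_{t\eta}\|^2$. Therefore
\[
E(f_t)\leq\widetilde E(t):=\av_\TT\log\|F_{t\eta}\|^2-\int\log\|F_{t\eta}\|^2d\nu,
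\]
with equality at $t=0$. The function $\widetilde E$ is smooth, and $\partial_t\partial_{\bar t}\widetilde E(0)=\av_\TT|\xi|^2-\int|\xi|^2d\nu$. Finally, $|\xi|\leq1$ almost everywhere on $\TT$.
\end{proof}

\subsection{Using the holonomy}
Let $\PP(T_Y)$ be the bundle of tangent lines. Let $Z\subset\PP(T_Y)$ be the set of $[v]$ for which the curvature endomorphism $R(v,\bar v)$ vanishes. For a smooth function $\psi$ on $\PP(T_Y)$ or on $T_Y$, let $\mathcal D\psi$ be the trace of the Levi form of $\psi$ on the horizontal subspace of the Levi-Civita connection.

\begin{lemma}\label{lem:psi}
There is a smooth real function $\psi$ on $\PP(T_Y)$ with $\mathcal D\psi\leq-1$ on $Z$.
\end{lemma}

\begin{proof}
The operator $\mathcal D$ differs from a positive multiple of the horizontal Laplacian by a vertical vector field given by the Ricci curvature, which is zero. The metric is real analytic \cite{DK}, so its holonomy algebra is spanned by the curvature and its covariant derivatives at any point \cite[II.10, III.9]{KN}. The holonomy group is transitive on tangent lines. Hence the horizontal vector fields are bracket generating, and the adjoint of $\mathcal D$ is hypoelliptic by H\"ormander's theorem \cite{Hor}.

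If the lemma fails, the Hahn--Banach theorem gives a non-zero measure on $Z$ which annihilates every $\mathcal D\psi$. By hypoellipticity it has a smooth density. But $\omega$ is not flat, so $Z$ is a proper real analytic subset. This is a contradiction.
\end{proof}

Choose smooth functions $\rho,\chi\colon\mathbb R\to[0,1]$ as follows. The function $\rho$ has support in $[\frac12,4]$ and equals $1$ on $[1,2]$. The function $\chi$ equals $1$ on $(-\infty,32]$ and $0$ on $[33,\infty)$. Put $\beta(z)=(1-|z|^2)^4$. For a map $g$ to $Y$ which is holomorphic near $\overline\DD$, set
\[
a(g)=\int_\DD\beta\,g^*\omega,\qquad \Psi(g)=\chi(a(g))\,\rho(|g'(0)|)\,\psi([g'(0)]).
\]
For a holomorphic family $g_t$ with field $\xi$, the number $\partial_t\partial_{\bar t}\Psi(g_t)|_{t=0}$ depends only on $g$ and $\xi$. We denote it by $\cL\Psi(g;\xi)$.

\begin{lemma}\label{lem:local}
There is a constant $C$ such that $|\cL\Psi(g;\xi)|\leq C\av_\DD|\xi|^2$. Moreover, any $n$ fields $\xi_1,\dots,\xi_n$ with Gram matrix $h$ satisfy
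\[
\sum_i\cL\Psi(g;\xi_i)\leq-\chi(a(g))\rho(|g'(0)|)+\tfrac1{100}\mathbf 1_{[1/2,4]}(|g'(0)|)+C\av_\DD|h-I|.
\]
\end{lemma}

\begin{proof}
We may assume that $a(g)\leq33$ and $\frac12\leq|g'(0)|\leq4$. Such maps form a normal family on $\DD$. Integration by parts gives
\[
\partial_ta=-\frac1\pi\int_\DD\beta_z\langle\xi,g'\rangle\,d\lambda,\qquad \partial_t\partial_{\bar t}a=\frac1\pi\int_\DD\beta_{z\bar z}|\xi|^2d\lambda.
\]
Note that $|\beta_z|^2\leq16(1-|z|^2)^2\beta$. By Cauchy--Schwarz, the region $\{|z|\geq r\}$ contributes at most $C(1-r)(\av_\DD|\xi|^2)^{1/2}$ to $|\partial_ta|$. With Cauchy's estimates for $\xi$ at $0$, this proves the first inequality.

If the second one fails for every $C$, then the first one provides a sequence of counterexamples with $\av_\DD|h-I|\to0$. A subsequence converges locally uniformly to a disc $g$ with a holomorphic unitary frame $(\xi_i)$. Such a frame is parallel. Thus $g^*T_Y$ is flat, and $[g'(0)]\in Z$.

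In the limit, $\langle\xi_i,g'\rangle$ is antiholomorphic, so $\beta_z\langle\xi_i,g'\rangle$ has mean zero on each circle $|z|=r$. Hence $\partial_ta\to0$ along the sequence. Also $\partial_t\partial_{\bar t}a\to\frac1\pi\int\beta_{z\bar z}\,d\lambda=0$. Since $\nabla_tg_t'=\nabla_z\xi_i\to0$, the velocity of the curve $t\mapsto g_t'(0)$ in $T_Y$ tends to the horizontal lift of $\xi_i(0)$. The function $|v|^2$ on $T_Y$ has zero horizontal derivative, and $\mathcal D|v|^2=-\mathrm{Ric}(v,\bar v)=0$. So $\sum_i\cL\Psi$ tends to $\chi\rho\,\mathcal D\psi([g'(0)])\leq-\chi\rho$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:discs}}
We first choose $w$ small, and then a parameter $\Lambda$ large. Constants $C$ depend on neither.

\emph{Step 1: an extremal disc.} Put $\epsilon=1/(4e)$, and define
\[
\mathsf R(f)=\Lambda|f'(0)|^{2\epsilon},\qquad M(\Lambda)=\sup_f\big(\mathsf R(f)-E(f)\big).
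\]
By \eqref{eq:poly} and \eqref{eq:coercive}, we have $\mathsf R\leq C\Lambda(1+E/w)^{1/2}$. So, for fixed $w$, the quantity $M(\Lambda)$ tends to infinity and is $O(\Lambda^2)$. There are therefore arbitrarily large $\Lambda$ with $M(2\Lambda)\leq8M(\Lambda)$. We take such a $\Lambda$, and write $M(\Lambda)=B^2$.

Let $\Sigma=\{1-4w\leq|z|\leq1-2w\}$, so that $\nu(\Sigma)=1/2$. Let $\mu$ be the measure $d\nu(z)\,ds/s$ on $\Sigma\times[w^{n+3}/B,\,w^{-n-3}/B]$. Put $f_{z,s}(\zeta)=f(z+s\zeta)$, and
\[
\Xi(f)=\int\Psi(f_{z,s})\,d\mu.
\]
For each $z$, only those $s$ with $\frac12\leq s|f'(z)|\leq4$ contribute, so $|\Xi|\leq C$. As $B$ is large we have $s<w$. For every function $\varphi\geq0$, Fubini's theorem then gives
\begin{equation}\label{eq:fubini}
\int\big(\av_{z+s\DD}\varphi\big)d\mu\leq C\log(1/w)\int\varphi\,d\nu.
\end{equation}

We minimize $E-\mathsf R+\sqrt w\,\Xi$ over all discs. Along a minimizing sequence, eventually $\mathsf R-E\geq B^2-1$, while $2\mathsf R-E\leq8B^2$. So $E$ is bounded. By normality and semicontinuity there is a minimizer $f$, and it satisfies
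\begin{equation}\label{eq:size}
E(f)\leq8B^2,\qquad \mathsf R(f)\geq B^2/2.
\end{equation}

\emph{Step 2: the second variation.} Let $(\Phi_i)$ be the frame of Lemma \ref{lem:frame}, and let $h$ be its Gram matrix. Since $\det h=1$, we have $\tr h\geq n$. The Levi form of $|v|^{2\epsilon}$ on a Hermitian vector space is at least $\epsilon^2|v|^{2\epsilon-2}$ times the metric. We use the minimality of $f$ along the variations of Lemma \ref{lem:frame}, let $j\to\infty$, and sum over $i$. This gives
\begin{equation}\label{eq:second}
\int|z|^2\tr h\,d\nu+\epsilon^2\mathsf R(f)\frac{\tr h(0)}{|f'(0)|^2}\leq n+\sqrt w\,\mathsf S,\qquad
\mathsf S:=\int\sum_i\cL\Psi\big(f_{z,s};(z\Phi_i)_{z,s}\big)d\mu.
\end{equation}
By Lemma \ref{lem:local} and \eqref{eq:fubini}, we have $|\mathsf S|\leq C\log(1/w)\int\tr h\,d\nu$. For small $w$, it follows that $\int(\tr h-n)\,d\nu\leq w^{2/5}$, and that the second term of \eqref{eq:second} is at most $1$. In terms of the eigenvalues $x_i$ of $h$,
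\[
\tr h-n=\sum(x_i-1-\log x_i)\geq C^{-1}\sum\min(|x_i-1|,|x_i-1|^2).
\]
Hence
\begin{equation}\label{eq:unitary}
\int|h-I|\,d\nu\leq Cw^{1/5}.
\end{equation}
Write $f'=\sum\gamma_i\Phi_i$, with $\gamma\colon\DD\to\CC^n$ holomorphic. Since $|f'(0)|^2\leq|\gamma(0)|^2\tr h(0)$, the bound on the second term of \eqref{eq:second} and \eqref{eq:size} give $|\gamma(0)|\geq\epsilon B/2$.

\emph{Step 3: the cut-off functions equal $1$ on a large set.} We have $|\gamma|^2\leq(\tr h)^{n-1}|f'|^2$. Also $\int|f'|^2d\nu\leq CB^2/w^2$, by \eqref{eq:coercive} and \eqref{eq:size}. H\"older's inequality yields $\int|\gamma|^{2/n}d\nu\leq C(B/w)^{2/n}$. By subharmonicity, $|\gamma|\leq Bw^{-n-1}$ within distance $w/2$ of $\Sigma$.

The mean of $\log|\gamma|$ on each circle $|z|=r$ is at least $\log(\epsilon B/2)$. So $|\gamma|\geq Bw^{n+2}$ on at least half of each such circle in $\Sigma$. By \eqref{eq:unitary}, the points $z\in\Sigma$ with
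\[
Bw^{n+2}\leq|\gamma(z)|\leq Bw^{-n-1},\qquad |h(z)-I|\leq\tfrac12
\]
form a set of $\nu$-measure at least $1/5$. For such a point, every $s$ with $1\leq s|f'(z)|\leq2$ belongs to our range of scales. By Cauchy's estimates, the oscillation of $\gamma$ on $z+s\DD$ is bounded independently of $B$. Hence $|\gamma|^2\leq2|\gamma(z)|^2\leq4|f'(z)|^2$ on this disc. If in addition $\av_{z+s\DD}|h-I|\leq1$, then
\[
a(f_{z,s})\leq s^2\av_{z+s\DD}|f'|^2\leq8s^2|f'(z)|^2\leq32.
\]
By \eqref{eq:fubini} and \eqref{eq:unitary}, the additional condition fails on a set of $\mu$-measure at most $Cw^{1/5}\log(1/w)$. Thus $\chi=\rho=1$ on a set of $\mu$-measure at least $\frac15\log2-Cw^{1/5}\log(1/w)\geq\frac1{10}$.

\emph{Step 4: conclusion.} The Gram matrix $|z|^2h$ of the fields $z\Phi_i$ also satisfies \eqref{eq:unitary}. Integrating the second inequality of Lemma \ref{lem:local}, we find
\[
\mathsf S\leq-\tfrac1{10}+\tfrac1{100}\log8+Cw^{1/5}\log(1/w)\leq-\tfrac1{20}.
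\]
Now \eqref{eq:second} gives $n(1-10w)\leq n-\sqrt w/20$, which is false for small $w$. \qed

\section{From fast discs to large polydiscs}\label{sec:poly}

In this section we prove Theorem \ref{thm:poly}.

\subsection{Large charts near a given point}
For a bounded operator $T$ of rank $d$ between Banach spaces, put
\[
D(T)=\sup\big|\det\big(\lambda_i(Tu_j)\big)_{1\leq i,j\leq d}\big|.
\]
Here the supremum is over vectors $u_j$ and linear forms $\lambda_i$ of norm at most $1$. Clearly $D(T)\leq(d\|T\|)^d$. Suppose that every unit vector in the image of $T$ has a preimage of norm at most $M$. Then an Auerbach basis of the image shows that $D(T)\geq M^{-d}$.

The next lemma combines Cramer's rule with the usual point selection argument of bubbling analysis. Its radius $\tau$ depends only on the \emph{logarithm} of the range of $|W|D$.

\begin{lemma}\label{lem:chart}
Let $\mathfrak B$ be the open ball of radius $\delta$ about $\ba_0$ in a Banach space, and let $\kappa$ be a holomorphic map from $\mathfrak B$ to a Banach space. Let $\cM\ni\ba_0$ be a closed complex submanifold of $\mathfrak B$ along which $d\kappa$ has finite rank $d$ and kernel $T\cM$. Let $W$ be a holomorphic function on $\cM$ with $W(\ba_0)\neq0$, and put $\Theta=|W|\,D(d\kappa)$. Assume that $\Theta\leq2^J\Theta(\ba_0)$ on $\cM$, for an integer $J\geq0$. Set
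\[
\tau=\frac{\delta}{8(d+1)(J+2)}.
\]
Then there are a point $\ba\in\cM$ with $\Theta(\ba)\geq\Theta(\ba_0)$, and a holomorphic map
\[
\Gamma\colon\{\xi\in T_\ba\cM:\|\xi\|<\tau\}\to\cM,\qquad\Gamma(0)=\ba,\quad d\Gamma(0)=\mathrm{id}.
\]
\end{lemma}

\begin{proof}
Put $\delta'=\delta/(J+2)$. Starting from $\ba_0$, move to a point of $\cM$ within distance $\delta'$ at which $\Theta$ is more than twice as large, for as long as this is possible. The process stops after at most $J$ moves. At the final point $\ba$, we have $\Theta\leq2\Theta(\ba)$ on $\cM'=\{\bb\in\cM:\|\bb-\ba\|\leq\delta'\}$.

Choose $\lambda_i$ and $u_j$ of norm at most $1$ such that $\Delta(\bb)=\det(\lambda_i(d\kappa_\bb u_j))$ satisfies $|\Delta(\ba)|\geq\frac12D(d\kappa_\ba)$. Let $\Delta_j(\bb,\xi)$ be the same determinant with $u_j$ replaced by $\xi$. For $\xi\in T_\ba\cM$ and $\bb\in\cM$, define
\[
V_\xi(\bb)=\frac{W(\bb)}{W(\ba)\Delta(\ba)}\Big(\Delta(\bb)\,\xi-\sum_j\Delta_j(\bb,\xi)\,u_j\Big).
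\]
If the forms $\lambda_i\circ d\kappa_\bb$ are independent, their common kernel is $T_\bb\cM$, and it contains $V_\xi(\bb)$ by Cramer's rule. If they are dependent, then $V_\xi(\bb)=0$. So $V_\xi$ is a holomorphic vector field on $\cM$, which depends linearly on $\xi$.

We have $V_\xi(\ba)=\xi$, and $\|V_\xi\|\leq4(d+1)\|\xi\|$ on $\cM'$. If $\|\xi\|<\tau$, the trajectory of $\ba$ moves by at most $\delta'/2$ in unit time. It exists up to time $1$ because $\cM$ is closed. We let $\Gamma(\xi)$ be its endpoint.
\end{proof}

\subsection{Choosing a disc}
Let $X$, $\sigma\in H^0(X,mK_X)$, $U$ and $\pi$ be as in Theorem \ref{thm:poly}. Embed $X\subset\PP^N$, and let $\omega$ be the Fubini--Study form. For $A\geq1$, consider the compact set $V_A=\{|\pi|\leq2-1/A\}$, and put
\[
L(A)=\log\sup\{|f'(0)|: f\colon\DD\to V_A\text{ holomorphic},\ \area f\leq A\}.
\]
This function is non-decreasing, and it is finite by Section \ref{sec:rat}. The fast sequence shows that $\limsup_{A\to\infty}L(A)/\log A=\infty$.

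Fix $0<\epsilon<1$. There are arbitrarily large $A$, with $L(A)/\log A$ arbitrarily large, such that
\begin{equation}\label{eq:borel}
L\big(A+1/L(A)\big)\leq(1+\epsilon)L(A).
\end{equation}
This is Borel's growth argument. As long as \eqref{eq:borel} fails, replace $A$ by $A+1/L(A)$. The increments decrease geometrically, and their sum is at most $1$ if the initial $L(A)$ is large. The process stops because $L$ is finite.

From now on, $A$ runs through a sequence of such values. We write $L=L(A)$ and $Q=A+L$, so that
\begin{equation}\label{eq:Q}
\log Q=o(L).
\end{equation}
Positive constants $c,C$ are independent of $A$, and may change from line to line.

\begin{lemma}\label{lem:start}
After a unitary change of coordinates, there is a disc $f^0$ in $V_A$, holomorphic near $\overline\DD$, with a lift $F^0\in\cA^{N+1}$ smooth on $\overline\DD$, such that:
\begin{enumerate}
\item $\area f^0\leq A$ and $|(f^0)'(0)|\geq e^L/4$;
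\item $|F^0|=1$ and $|(F^0)'|\leq CA^2$ on $\TT$;
\item $|F^0|\geq e^{-CAL}$ on $\overline\DD$, and $|F^0(z)|\geq c$ for $|z|\geq r:=1-A^{-2}$;
\item for $\zeta\in\TT$, the projection $\pr\colon T_{F^0(\zeta)}\widehat X\to\CC^{n+1}$ to the first $n+1$ coordinates has an inverse of norm at most $CA$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $f\colon\DD\to V_A$ with $\area f\leq A$ and $|f'(0)|\geq e^L/2$. By the definition of $L$, we have $|f'|\leq4e^L$ on $\DD_{3/4}$. Cut $\{\frac12<|z|<\frac34\}$ into $\lceil2A\rceil$ annuli of equal width. One of them carries area at most $1/2$. Let $r_0$ be its middle radius, and put $f^0(z)=f(r_0z)$. Then (1) holds. By Section \ref{sec:rat}, $|(f^0)'|\leq CA$ for $1-c/A\leq|z|\leq1$.

Let $u=u_{f^0}$ be the Green potential, and choose $F^0$ with $|F^0|^2=e^{-u}$. Splitting the integral defining $u$ at $|z-\zeta|=e^{-L}$ gives $u\leq CAL$. The Green kernel is at most $(1-|z|^2)(1-|\zeta|^2)/|z-\zeta|^2$. Use this bound for $|\zeta|\leq1-c/A$, and the bound on $(f^0)'$ elsewhere. We get $u(z)\leq CA^2(1-|z|)$ for $|z|\geq1-c/(2A)$. This proves (3). It also proves (2), since $|(F^0)'|^2=|(f^0)'|^2+|u_z|^2$ on $\TT$.

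The planes $T_{F^0(\zeta)}\widehat X$ form a curve of length at most $CA$ in the Grassmannian. For small $t$, it is covered by $CA/t$ balls of radius $t$. The planes on which $\pr$ is not injective form a complex hypersurface, whose $2t$-neighbourhood has volume $O(t^2)$. So a random unitary translate of the curve comes within distance $t$ of this hypersurface with probability $O(At)$. Taking $t=c/A$ gives (4).
\end{proof}

\subsection{The manifold of nearby discs}
Write $G^0=\pr F^0$. By Lemma \ref{lem:start}(4), the cone $\widehat X$ is, near $F^0(\zeta)$, the graph of a holomorphic map $\varphi_\zeta$ over the ball of radius $c/A^2$ about $G^0(\zeta)$. This map depends continuously on $\zeta\in\TT$, and $|d\varphi_\zeta|\leq CA$. For $G\in\cA^{n+1}$ close to $G^0$, we define continuous maps on $\TT$ by
\[
y_G(\zeta)=\varphi_\zeta(G(\zeta)),\qquad F=(G,y_G).
\]
Choose a linear form $\ell$ of norm $1$ with $\ell(F^0(0))=|F^0(0)|$, and put $x^0=F^0(0)/\ell(F^0(0))$. Let $\mathfrak B$ be the ball of radius $\delta=Q^{-C_0}$ about $\ba_0=(G^0,x^0)$ in $\cA^{n+1}\times\CC^{N+1}$. Here products carry the maximum norm, and $C_0$ is a large constant. Define a holomorphic map
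\[
\kappa\colon\mathfrak B\to\big(C^0(\TT)/\cA\big)^{N-n}\times\CC^{N+1},\qquad
\kappa(G,x)=\big([y_G],\ \av_\TT F-\ell(\av_\TT F)\,x\big).
\]
It satisfies $\|d\kappa\|\leq CA$. At a zero of $\kappa$, the map $F$ belongs to $\cA^{N+1}$ and takes values in $\widehat X$. Moreover $F(0)=\ell(F(0))x$, and $|F-F^0|\leq CA\delta$ on $\overline\DD$.

Let $\cM$ be the set of zeros of $\kappa$ for which $F(\overline\DD)\subset\varpi^{-1}(U)$. A point of $\cM$ defines a disc $f=\varpi\circ F$, and $x$ is the coordinate of $f(0)$ in the affine chart $\ell=1$. Since $|x|\leq2$, the Euclidean metric of this chart is uniformly comparable with $\omega$ at $f(0)$.

\begin{lemma}\label{lem:M}
The following statements hold.
\begin{enumerate}
\item On $\cM$, we have $|f'(0)|\leq Ce^{(1+\epsilon)L}$ and $e^{-CAL}\leq|\ell(F(0))|\leq2$.
\item The set $\cM$ is a closed complex submanifold of $\mathfrak B$ with tangent space $\ker d\kappa$. This kernel consists of the pairs $\big(\pr\eta,\ d(y/\ell)(\eta(0))\big)$ with $\eta\in\cT_F\subset\cA^{N+1}$.
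\item The rank $d$ of $d\kappa$ is constant on $\cM$, and $d\leq Q^C$.
\item We have $D(d\kappa_{\ba_0})\geq\exp(-Q^C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The maximum principle for $\pi\circ f$ shows that $f$ takes values in $V_{A+1/L}$, if $C_0$ is large. Jensen's formula reads
\[
\av_\TT\log|F|^2-\av_{r\TT}\log|F|^2=\int_\DD\min\big(\log|z|^{-2},\log r^{-2}\big)f^*\omega.
\]
For $F^0$, this quantity is at most $A\log r^{-2}$. Passing from $F^0$ to $F$ changes it by at most $CA\delta$, by Lemma \ref{lem:start}(3). Hence $\int_{\DD_r}f^*\omega\leq A+1/L$. Now \eqref{eq:borel} gives $|f'|\leq4e^{(1+\epsilon)L}$ on $\DD_{1/2}$. Jensen's formula on $\DD_r$ then gives $-\log|F(0)|\leq CAL$. As $|x|\leq2$, this proves (1).

(2) Consider a sequence in $\cM$ which converges in $\mathfrak B$. The lifts $F$ converge uniformly, and they are bounded away from $0$ on $\{|z|\geq r\}$. The discs have bounded area on $\DD_r$, and lie in the compact set $V_{A+1/L}$. As $U$ contains no rational curve, a subsequence converges locally uniformly on $\DD_r$. Locally, each lift is thus a nowhere vanishing function times a lift that converges to a nowhere vanishing limit. By Hurwitz's theorem, the limit of the $F$ has no zero. So $\cM$ is closed.

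The first component of $d\kappa$ kills $\dot G$ if and only if $\eta=(\dot G,d\varphi_\zeta\dot G)$ extends holomorphically to $\DD$, in which case $\eta\in\cT_F$. The second component then determines $\dot x$. This gives the description of the kernel. It also shows that $d\kappa$ has rank $d=d'+N+1$, where $d'$ is the codimension of $\pr\cT_F$ in $\cA^{n+1}$.

The bundle map $\pr\colon F^*T\widehat X\to\CC^{n+1}$ is invertible near $\TT$. So $\pr\cT_F$ is defined by finitely many conditions on jets at points of $\DD$, and $d'$ is the number of zeros of the determinant of this bundle map.

Fix a point of $\cM$. Near it, $\cM$ lies in the submanifold of codimension $d$ cut out by $d$ suitable scalar components of $\kappa$. The tangent space of that submanifold is $\ker d\kappa$. The $F_i^k$ generate the unit ideal of $\cA$. Lemma \ref{lem:deform} with $b=1$ therefore gives a holomorphic map to $\cM$ whose differential is an isomorphism onto $\ker d\kappa$. By the inverse function theorem, $\cM$ coincides locally with that submanifold.

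(3) Let $\widehat\sigma$ be the $m$-canonical form on $\varpi^{-1}(U)$ which equals $\sigma\otimes(dt/t)^m$ in any local trivialization with fibre coordinate $t$. It has no zeros, so
\[
\jmath=(dy_0\wedge\dots\wedge dy_n)^m/\widehat\sigma
\]
is a holomorphic function. The number $md'$ is the winding number of $\jmath\circ F$ along $\TT$. By Lemma \ref{lem:start}, we have $A^{-C}\leq|\jmath\circ F^0|\leq C$ and $|(\jmath\circ F^0)'|\leq CA^2$ on $\TT$. So the winding number of $\jmath\circ F^0$ is at most $A^C$. If $C_0$ is large, then $\jmath\circ F$ has the same winding number.

(4) Carleson's corona theorem comes with a bound which is polynomial in the inverse of the lower bound on the data \cite[VIII.2]{Gar}. By Lemma \ref{lem:start}(3), it gives $b_i\in H^\infty$ with $\sum b_i(F_i^0)^k=1$ and $\|b_i\|\leq e^{CAL}$. After dilating the $b_i$ slightly and dividing by the resulting sum, we may assume that $b_i\in\cA$. By \eqref{eq:JSJ}, the matrix $\Pi=1-SJ$ is then a pointwise projection onto $T_{F^0}\widehat X$. Its entries lie in $\cA$ and have norm at most $e^{CAL}$.

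Suppose that $d\kappa_{\ba_0}(\dot G,\dot x)$ has norm $1$. Then $\eta=(\dot G,d\varphi_\zeta\dot G)$ can be written as $\eta_++\eta_-$, with $\eta_+\in\cA^{N+1}$ and $\|\eta_-\|\leq C$. We have $\Pi\eta_+\in\cT_{F^0}$, and $\eta-\Pi\eta_+=\Pi\eta_-$ on $\TT$. Replace $\dot G$ by $\dot G-\pr\Pi\eta_+$. This does not change the first component of the image, and now $\|\dot G\|\leq e^{CAL}$. By (1), the second component is restored by some $\dot x$ of norm at most $e^{CAL}$. Hence $D(d\kappa_{\ba_0})\geq e^{-CALd}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poly}}
\emph{Step 1: a disc with large derivative and a large chart.} The map $x'=(F/\ell(F))'(0)$ is holomorphic on $\cM$, and $|x'|$ is comparable with $|f'(0)|$. Choose a linear form $\ell'$ of norm $1$ with $|\ell'(x')|=|x'|$ at $\ba_0$. By Lemma \ref{lem:M}, there is a positive integer $K\leq Q^C$ such that $D(d\kappa)\leq2^KD(d\kappa_{\ba_0})$ on $\cM$.

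We apply Lemma \ref{lem:chart} with $W=\ell'(x')^K$. By Lemma \ref{lem:M}(1) we may take $J\leq Q^C$. We obtain a point $\ba\in\cM$ and a map $\Gamma$, with
\[
\tau\geq Q^{-C}.
\]
From now on, $F$ and $f$ correspond to $\ba$. The inequality $\Theta(\ba)\geq\Theta(\ba_0)$ implies $|W(\ba)|\geq2^{-K}|W(\ba_0)|$, and so
\begin{equation}\label{eq:speed}
|f'(0)|\geq ce^L.
\end{equation}
We identify $T_\ba\cM$ with $\cT_F$. The norm of $\eta$ as a tangent vector is then comparable with $\|\pr\eta\|+|d\varpi(\eta(0))|$.

\emph{Step 2: a frame of tangent vectors.} The closure of $\pr\cT_F$ in $(H^2)^{n+1}$ is a shift invariant subspace of codimension $d'$, defined by the same jet conditions. By the Beurling--Lax theorem \cite{Lax}, it is generated by the columns of a square matrix $\mathsf B$ which is unitary on $\TT$. As the codimension is finite, $\mathsf B$ is rational and $\det\mathsf B$ has $d'$ zeros in $\DD$. The columns of $\mathsf B$ lift to $\eta_0,\dots,\eta_n\in\cT_F$, with $\|\pr\eta_i\|=1$.

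Consider the holomorphic function
\[
\widehat\sigma(\eta_0,\dots,\eta_n)=(\det\mathsf B)^m/(\jmath\circ F).
\]
Its numerator and denominator have the same number of zeros, so it has none. Its modulus is at least $c$ on $\TT$, hence also at $0$.

Put $\xi_i=d\varpi(\eta_i(0))\in T_{f(0)}X$. Multiply $\mathsf B$ on the right by a constant unitary matrix, given by the singular value decomposition. We may then assume that $\xi_0=0$, and that $\xi_1,\dots,\xi_n$ are orthogonal, of lengths $h_1\geq\dots\geq h_n$. Computing $\widehat\sigma$ with the fibre coordinate $\ell$, we obtain
\begin{equation}\label{eq:det}
h_1\cdots h_n\,\Big|\frac{\ell(\eta_0(0))}{\ell(F(0))}\Big|\geq c.
\end{equation}

The tangent vectors $\eta_0$ and $z\eta_1$ have norm $1$. On the disc $t\mapsto\Gamma(t\eta_0)$, $|t|<\tau$, the real part of the holomorphic function $\log\ell(F(0))$ lies in $[-CAL,1]$. Its derivative at $0$ is the last factor of \eqref{eq:det}, which is thus at most $CAL/\tau$. On the disc $t\mapsto\Gamma(tz\eta_1)$, the map $x'$ is bounded by $Ce^{(1+\epsilon)L}$, and its derivative at $0$ has length comparable with $h_1$. We conclude that
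\begin{equation}\label{eq:h}
h_1\cdots h_n\geq Q^{-C},\qquad h_1\leq Q^Ce^{(1+\epsilon)L}.
\end{equation}

\emph{Step 3: the polydisc.} Note that $p\leq n$. Among $\xi_1,\dots,\xi_p$, discard the vector which makes the smallest angle with the line $\CC f'(0)$. Let $I$ be the set of the remaining $p-1$ indices. The distance from $f'(0)$ to the span of the $\xi_i$, $i\in I$, is at least $|f'(0)|/\sqrt p$.

The tangent vectors $\eta_i/\max(1,h_i)$ have norm at most $C$. For $t\in\DD^{I}$ and a small constant $c$, let $H(\cdot,t)$ be the disc corresponding to
\[
\Gamma\Big(c\tau\sum_{i\in I}\frac{t_i\eta_i}{\max(1,h_i)}\Big).
\]
Then $H\colon\DD^p\to X$ is holomorphic. By \eqref{eq:speed},
\begin{equation}\label{eq:jac}
|\partial_1H\wedge\dots\wedge\partial_pH|(0)\geq Q^{-C}e^L\prod_{i=2}^p\min(1,h_i).
\end{equation}

Let $s$ be the number of indices $i$ with $h_i>1$. If $s\geq p$, the product in \eqref{eq:jac} equals $1$. If $s=0$, it is at least $h_1\cdots h_n\geq Q^{-C}$. If $1\leq s\leq p-1$, it equals $h_{s+1}\cdots h_p$, and \eqref{eq:h} gives
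\[
h_{s+1}\cdots h_p\geq(h_{s+1}\cdots h_n)^{\frac{p-s}{n-s}}\geq Q^{-C}\exp\Big(-(1+\epsilon)\frac{s(p-s)}{n-s}L\Big).
\]
Now $s(p+1-s)\leq(p+1)^2/4<n$, which means that $s(p-s)<n-s$. So if $\epsilon$ was chosen small enough in terms of $n$, the right-hand side of \eqref{eq:jac} is at least $Q^{-C}e^{cL}$ in every case. By \eqref{eq:Q} it tends to infinity. Hence $X$ is not $p$-analytically hyperbolic. \qed

\section{Positivity of the canonical bundle}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:rat}, the canonical bundle is nef, and it has positive degree on every rational curve. Assume that it is semiample. Let $\phi\colon X\to\PP^q$ be the morphism given by $|mK_X|$, with $m$ so divisible that $\phi$ has connected fibres.

Suppose that $K_X$ is not big. A general fibre $X_0$ of $\phi$ is then a manifold of positive dimension with torsion canonical bundle. By the Beauville--Bogomolov theorem \cite{Bea}, it has a finite \'etale cover which is a product of an abelian variety and of manifolds as in Theorem \ref{thm:discs}.

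Assume first that this cover is an abelian variety. It extends to a finite \'etale cover of $\phi^{-1}(\Delta)$, where $\Delta$ is a small polydisc in $\phi(X)$ around $\phi(X_0)$. This is a family of complex tori. After shrinking $\Delta$, it carries a nowhere vanishing vertical holomorphic vector field, which is complete. Its flow gives a holomorphic map $\CC\times\DD^{p-1}\to X$ of rank $p$. This contradicts the hyperbolicity of $X$.

Otherwise, a manifold $Y$ as in Theorem \ref{thm:discs} is immersed in $X_0$, and so $X_0$ carries a fast sequence of discs. Choose coordinates on $\PP^q$ with $\phi(X_0)=[1:0:\dots:0]$. Let $\sigma\in H^0(X,mK_X)$ be the pull-back of the first coordinate. Then $\phi$ restricts to a proper map $\pi\colon U=\{\sigma\neq0\}\to\CC^q$, with $\pi^{-1}(0)=X_0$. A complete curve in $U$ has canonical degree zero, so it is not rational. Theorem \ref{thm:poly} now gives a contradiction.

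Thus $K_X$ is big, and $\phi$ is birational onto its image. By Kawamata's theorem \cite{Kaw}, its exceptional locus is covered by contracted rational curves. These would have canonical degree zero, so there are none. Therefore $\phi$ is finite, and $K_X$ is ample.
\end{proof}

\end{document}
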